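\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\cJ{\mathcal{J}}
\def\cE{\mathcal{E}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\Res}{Res}

\title{Stokes operators classify generic saddle-nodes\\ with arbitrary resonances and small divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study germs of holomorphic vector fields with one zero eigenvalue in any dimension. This class contains the irregular singularities of non-autonomous Hamiltonian systems with several degrees of freedom, and the Hopf-zero singularity. In general such germs have no sectoral normalization. We prove that, on an open and dense set, the formal normal form and the Stokes operators are nevertheless a complete system of analytic invariants. Resonances are arbitrary and no arithmetic condition is needed. The reason is the divergence of the formal center manifold, and we find the sharp condition on its Stokes phenomenon under which every formal conjugacy that matches the Stokes operators converges.
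\end{abstract}

\section{Introduction}

Our subject is the analytic classification of irregular singular systems
\begin{equation}\label{eq:system}
x^2\tfrac{dy}{dx}=F(x,y),\qquad (x,y)\in(\C\times\C^d,0),\quad F(0,0)=0,
\end{equation}
and, more generally, of germs of holomorphic saddle-node vector fields
\begin{equation}\label{eq:X}
X=(x^2+\ldots)\,\partial_x+\sum_{l=1}^d(\lambda_ly_l+\ldots)\,\partial_{y_l}.
\end{equation}
The dots stand for arbitrary terms of order at least 2 in $(x,y)$, other than $x^2$ in the first component. Throughout, \emph{the eigenvalues $\lambda_1,\ldots,\lambda_d$ are non-zero and have pairwise distinct arguments}. They may satisfy any resonance relations and be arbitrarily Liouvillian.

The classical method is to normalize $X$ on sectors in $x$ times a polydisc in $y$, and to take the transition maps as invariants. It was carried out by Martinet and Ramis \cite{MR} for $d=1$ (see \cite{Te} for vector fields), and by Stolovitch \cite{St} for 1-resonant germs, under conditions on the residues and on the restriction to $x=0$; see also \cite{BS,CS,DK}. For $\lambda_2=-\lambda_1$ it was carried out by Bittmann \cite{Bi} under positivity and integrability assumptions, and by Klime\v s \cite{K} for Hamiltonian systems with one degree of freedom and their confluence. The article \cite{K} is our starting point. Its method cannot reach two degrees of freedom: at $x=0$ a sectoral normalization would give a convergent Birkhoff normalization, and generically there is none \cite{Si}.

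The Stokes operators still exist as formal objects. They encode \'Ecalle's holomorphic invariants \cite{E1,E2}. The completeness statements of that theory exclude two sources of small divisors, quasi-resonance and nihilence, which are known to produce further invariants. Nihilence is typical of Hamiltonian and volume-preserving germs. Our thesis is that generic saddle-nodes have no further invariants, even within these classes.

The field $X$ has a formal center manifold $y=\hat y(x)$, with one singular direction of Borel summation for each $\lambda_l$. Call $\lambda_l$ \emph{active} if the sum of $\hat y$ jumps in that direction.

\begin{theorem*}
Suppose that $0$ is not in the convex hull of the inactive eigenvalues of $X$; this holds, for instance, if all eigenvalues are active. Then the formal normal form and the Stokes operators determine $X$ up to analytic conjugacy.
\end{theorem*}

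The precise statement is Theorem~\ref{thm:class}. The hypothesis holds on an open dense set (Proposition~\ref{prop:generic}) and is sharp (Proposition~\ref{prop:sharp}). Section~\ref{sec:appl} applies it to Hamiltonian systems with any number of degrees of freedom, and to the Hopf-zero singularity. We also obtain a smooth rigidity statement (Corollary~\ref{cor:smooth}). We do not treat confluent families, nor the question of which Stokes operators occur.

The idea of the proof is the following. In the variable $q=e^{-\lambda_i/x}$, two consecutive sums of $\hat y$ look like two lines crossing at $q=0$. By Hartogs' theorem, a function holomorphic on the $r$-neighborhoods of two crossing lines in $\C^2$ extends to distance about $\sqrt r$ from the crossing. We prove a version of this for finite jets and use the dynamics to carry the gain back to a fixed compact set. A small radius of convergence thus improves itself. The transport uses a logarithmic convexity argument in the spirit of \cite{AN}. Non-vanishing Stokes constants were used for a different purpose, quasi-analyticity, in \cite{RSS}.

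\section{The center manifold and the formal model}

We put $t=-1/x$, so that $x^2\partial_x=\partial_t$. Directions and sectors refer to $t$, and functions on sectors are defined for large $|t|$. We use the maximum norm on $\C^m$. A superscript ${\le}N$ denotes truncation of a series at degree $N$.

\subsection{Prenormal form}

Let $y=\hat y(x)=O(x^2)$ be the unique formal invariant curve of $X$ tangent to the $x$-axis. We write $f=O(t^{-2})$ for a function which, on any prescribed polydisc in the other variables, is holomorphic near $x=0$ and divisible by $x^2$.

\begin{lemma}\label{lem:pre}
There is a substitution $y=P(x)+x^4Q(x)v$, with $P,Q$ polynomial and $Q(0)=I$, after which $X=U\cdot Z$. Here $U=U(x,0)+O(t^{-2})$ is a unit and
\[
Z=\partial_t+\big(\Lambda(t)v+f(t,v)\big)\partial_v,\qquad
\Lambda(t)=\diag(\lambda_l+\mu_l/t),\quad f=O(t^{-2}).
\]
\end{lemma}

\begin{proof}
Take $P=\hat y^{\le8}$ and, at first, $Q=I$. Then $X\cdot x=x^2+O(x^3)$ depends on $v$ only at order $x^4$, so $X\cdot x=x^2U$. The invariance of $\hat y$ gives $X\cdot(y-P)=x^4B(x)v+O(x^8)$ with $B(0)=\diag(\lambda_l)$. Hence $U^{-1}X\cdot v=(B(0)+xB_1)v+O(x^2)$. As the $\lambda_l$ are distinct, a factor $Q=I+xQ_1$ removes the off-diagonal part of $B_1$.
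\end{proof}

\subsection{The ramified center manifold}

We use the following case of the theorem of Braaksma \cite{Br} and Ramis--Sibuya \cite{RS}.

\begin{theorem}\label{thm:sum}
Let $\hat W$ be a formal power series solution of $x^m\frac{dW}{dx}=F(x,W)$, with $F$ analytic. Suppose that all exponential factors of the linearization along $\hat W$ have the form $e^{\omega t}$, $\omega\in\C$. Then $\hat W$ is 1-summable in every direction $\theta$, except possibly those where $\omega e^{i\theta}<0$ for one of these $\omega$. Its sums are solutions.
\end{theorem}

Fix a finite cyclically ordered set of directions $\theta_j$, with gaps at most $\frac\pi2$, containing the $d$ directions where $\lambda_le^{i\theta}<0$. By Lemma~\ref{lem:pre} and Theorem~\ref{thm:sum}, the sums of $\hat y$ in the directions between $\theta_j$ and $\theta_{j+1}$ form a single solution $y_j$. It is Gevrey-1 asymptotic to $\hat y$ on the closed subsectors of
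\[
\Sigma_j=\{\theta_j-\tfrac\pi2<\arg t<\theta_{j+1}+\tfrac\pi2\}.
\]
As is classical, it is the only solution with this expansion on a subsector of opening greater than $\pi$. Following \cite{K}, we call the collection of branches $y_j$ the \emph{ramified center manifold}. The jump
\[
\Delta_j=y_j-y_{j-1}
\]
is exponentially small on the closed subsectors of $|\arg t-\theta_j|<\frac\pi2$.

\begin{definition}
The eigenvalue $\lambda_l$ is \emph{active} if $\Delta_j\not\equiv0$ for the index $j$ with $\lambda_le^{i\theta_j}<0$. Let $\cJ$ be the set of such $l$. Our hypothesis is
\begin{equation}\label{eq:D}
0\notin\operatorname{conv}\{\lambda_l:\ l\notin\cJ\}.\tag{D}
\end{equation}
\end{definition}

\begin{proposition}\label{prop:generic}
Fix the $\lambda_l$. Among the bounded fields \eqref{eq:X} on a given polydisc, those whose eigenvalues are all active form an open dense set. The same holds within the classes of systems \eqref{eq:system}, of Hamiltonian systems, and of divergence-free fields.
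\end{proposition}

\begin{proof}
The Borel sums depend holomorphically on $X$. So the condition $\Delta_j\not\equiv0$ is open, and on a complex line it fails either everywhere or on a discrete set. Join $X$ by a line to
\[
x^2\partial_x+\textstyle\sum_l\big((\lambda_l-\nu x)y_l+x^2\big)\partial_{y_l},
\]
with $\nu=0$, or $\nu=2/d$ in the divergence-free case. The line stays in the class considered. For this last field the coefficients of $\hat y_l$ satisfy $a_2\ne0$ and $\lambda_la_n=(n-1+\nu)a_{n-1}$ for $n>2$. So $\hat y_l$ diverges, and its sum jumps in its only singular direction.
\end{proof}

\subsection{Model vector fields}

\begin{definition}
A \emph{model} is a formal field $X_0$ of the form \eqref{eq:X} in variables $(x,u)$, which commutes with $\sum\lambda_lu_l\partial_{u_l}$, and in which the coefficient of each $u^k$ is polynomial in $x$. A \emph{normalization} of $X$ is a formal diffeomorphism $\hat\Psi=\sum_k\hat\Psi_k(x)u^k$ with $X_0\cdot\hat\Psi=X\circ\hat\Psi$.
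\end{definition}

Every $X$ has a model. Indeed, start from a Poincar\'e--Dulac normal form and grade it by homogeneity in $u$. Its part of degree zero is $a(x)\partial_x+\sum b_l(x)u_l\partial_{u_l}$. This becomes polynomial after a change of $x$ and a rescaling of the $u_l$ by series in $x$. In each positive degree its adjoint action is a linear differential operator in $x$ with finite-dimensional cokernel, so the remaining terms can be made polynomial degree by degree. For a system \eqref{eq:system} all these changes can be taken \emph{fibered}, that is, preserving $x$. For a Hamiltonian system they can also be taken symplectic on the fibers.

\begin{lemma}\label{lem:Psi}
Each $\hat\Psi_k$ is 1-summable in all but finitely many directions.
\end{lemma}

\begin{proof}
We have $a(x)\hat\Psi_0'=X(\hat\Psi_0)$. The $\hat\Psi_k$ with $|k|=m>0$ solve a linear system whose right side involves only coefficients of lower degree and their derivatives. Together, those with $|k|\le m$ solve a meromorphic system with block triangular linearization. The diagonal blocks have the form $\frac{dW}{dt}=(D+O(1/t))W$ with $D$ constant and diagonal, so Theorem~\ref{thm:sum} applies.
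\end{proof}

We write $\Psi_k^{\theta\pm}$ for the sums in the directions $\theta\pm0$, and $\Psi^{\theta\pm}=\sum\Psi_k^{\theta\pm}u^k$. In general these series diverge in $u$.

\section{The convergence theorem}

Let $\hat\Phi$ be a formal conjugacy between two germs $X,\tilde X$ of the form \eqref{eq:X}, so that $X\cdot\hat\Phi=\tilde X\circ\hat\Phi$. A function is called \emph{negligible} if it is $O(e^{-c|t|})$ for every $c$.

\begin{definition}\label{def:unr}
The conjugacy $\hat\Phi$ is \emph{unramified} if there are formal series
\[
\Phi_j=\sum_k\phi_{j,k}(t)\,(y-y_j(t))^k
\]
with the following properties.
\begin{itemize}
\item[(a)] On the closed subsectors of $\Sigma_j$, each $\phi_{j,k}$ is holomorphic and asymptotic to $\frac1{k!}\partial_y^k\hat\Phi(x,\hat y(x))$. Moreover $X\cdot\Phi_j=\tilde X\circ\Phi_j$.
\item[(b)] For each $j$ there is an arc going to infinity with $\arg t\to\theta_j$, along which, for all $k,c$ and all sufficiently large $N$,
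\[
\partial_y^k\Phi_{j-1}^{\le N}(t,y_j(t))=k!\,\phi_{j,k}(t)+O(e^{-c|t|}).
\]
\end{itemize}
\end{definition}

Condition (b) is Whitney's compatibility condition for jets along two curves that approach each other. No uniformity in $k$ is required.

\begin{lemma}\label{lem:equal}
Let two series along the same branch satisfy the conjugacy equation, with bounded coefficients on a sector. If their coefficients differ by negligible functions along an arc going to infinity, then the series are equal. In particular $\Phi_j=\Phi_{j-1}$ when $\Delta_j\equiv0$.
\end{lemma}

\begin{proof}
In the lowest degree where they differ, the difference solves a homogeneous linear system in $t$ with bounded coefficients. A non-zero solution is bounded below by $ce^{-C|t|}$.
\end{proof}

\begin{theorem}[Convergence]\label{thm:conv}
If $X$ satisfies \eqref{eq:D}, then every unramified formal conjugacy from $X$ to a germ $\tilde X$ converges.
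\end{theorem}

\begin{corollary}[Smooth rigidity]\label{cor:smooth}
Let $X$ satisfy \eqref{eq:D}. Suppose that the complex flows of $X$ and $\tilde X$ are conjugate by a germ of $C^\infty$ diffeomorphism whose Taylor series at $0$ involves only $(x,y)$, and not $(\bar x,\bar y)$. Then this series converges, so $X$ and $\tilde X$ are holomorphically conjugate.
\end{corollary}

Both proofs are postponed to Section~\ref{sec:proof}.

\section{Stokes operators and analytic classification}

\subsection{Stokes operators}

The series $\Psi^{\theta+}$ and $\Psi^{\theta-}$ may be centered on different curves, so they cannot be compared as formal series in $u$. They can be compared on exponentially small arguments.

Let $\cE_\theta$ be the set of continuous germs at infinity on the ray $\arg t=\theta$ that are $O(e^{-c|t|})$ for some $c>0$, taken modulo negligible germs. A formal power series whose coefficients are bounded germs can be evaluated on elements of $\cE_\theta$. Indeed, its terms then decay at exponential rates that tend to infinity, so they can be summed after each is cut off on a bounded part of the ray. The result is well defined modulo negligible germs, and evaluation is compatible with composition.

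Expand $\Psi^{\theta\pm}(x+\xi,u)$ in powers of $(\xi,u)$. The linear part has a bounded inverse, so we get a bijection from $\cE_\theta^{1+d}$ onto $\Psi_0^{\theta\pm}+\cE_\theta^{1+d}$. The two targets coincide, because $\Psi_0^{\theta+}-\Psi_0^{\theta-}$ is exponentially small.

\begin{definition}
The \emph{Stokes operators} of $(X,\hat\Psi)$ are the bijections
\[
\mathscr S_\theta=(\Psi^{\theta+})^{-1}\circ\Psi^{\theta-}:\ \cE_\theta^{1+d}\to\cE_\theta^{1+d}.
\]
\end{definition}

They equal the identity for all but countably many $\theta$. When sectoral normalizations exist, as in \cite{MR,Bi,K}, they are the expansions of the usual sectoral isotropies. As in those works, $\hat\Psi$ is unique up to a formal isotropy of $X_0$. The \emph{analytic invariant} of $X$ is the collection $(X_0,\{\mathscr S_\theta\})$, taken up to the choice of normalization.

\subsection{Analytic classification}

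\begin{theorem}[Analytic classification]\label{thm:class}
Let $X$ satisfy \eqref{eq:D}, and let $\hat\Psi,\hat\Upsilon$ be normalizations of $X,\tilde X$ with the same model. Then $\hat\Phi=\hat\Upsilon\circ\hat\Psi^{-1}$ converges if and only if $(X,\hat\Psi)$ and $(\tilde X,\hat\Upsilon)$ have the same Stokes operators.

Consequently, a germ is analytically conjugate to $X$ if and only if it has the same analytic invariant.
\end{theorem}

\begin{proof}
If $\hat\Phi$ converges to $\Phi$, then $\Upsilon^{\theta\pm}=\Phi\circ\Psi^{\theta\pm}$, and the operators agree.

Conversely, suppose that they agree, and put $\Phi^{\theta\pm}=\Upsilon^{\theta\pm}\circ(\Psi^{\theta\pm})^{-1}$. By uniqueness, the curve $\Psi_0^{\theta\pm}$ is the graph of the sum of $\hat y$ in the direction $\theta\pm0$. So $\Phi^{\theta\pm}$ is a series along a branch $y_j$, and it solves the conjugacy equation. Each of its coefficients is built from finitely many $\Psi_k^{\theta\pm},\Upsilon_k^{\theta\pm}$. It therefore has the expansion required in Definition~\ref{def:unr}(a) on the closed subsectors of $|\arg t-\theta|<\frac\pi2$, and it changes with $\theta$ in finitely many directions only.

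The $x$-component of $\Psi_0^{\theta+}$ is $x+O(x^2)$, so it maps the ray to an arc with $\arg t\to\theta$. Over this arc, $\Phi^{\theta+}$ and $\Phi^{\theta-}$ take the same values, modulo negligible germs, at all points exponentially close to the center manifold. Re-expand $\Phi^{\theta-}$ about the branch of $\Phi^{\theta+}$, and subtract. We obtain a series $\sum c_k(t)w^k$ with bounded coefficients that vanishes for all exponentially small $w$.

Substitute $w=e^{-|t|}a$, with $a$ in the grid $\{0,\ldots,N\}^d$. Interpolation gives $c_ke^{-|k||t|}=O(e^{-(N+1)|t|})$ for $|k|\le N$. Since $N$ is arbitrary, all the $c_k$ are negligible.

For $\theta_j<\theta<\theta_{j+1}$, Lemma~\ref{lem:equal} now gives $\Phi^{\theta+}=\Phi^{\theta-}$. So these series glue, coefficient by coefficient, to a series $\Phi_j$ on $\Sigma_j$. For $\theta=\theta_j$ we have obtained condition (b). Thus $\hat\Phi$ is unramified, and Theorem~\ref{thm:conv} applies.
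\end{proof}

\subsection{Sharpness of the hypothesis}

\begin{proposition}\label{prop:sharp}
Let $\lambda_1,\ldots,\lambda_d$ and $\cJ$ violate \eqref{eq:D}. Then there are two germs with these eigenvalues and this active set, and a divergent formal conjugacy between them that matches their Stokes operators.
\end{proposition}

\begin{proof}
The field $X=x^2\partial_x+\sum_l(\lambda_l-x)y_l\partial_{y_l}+x^2\sum_{l\in\cJ}\partial_{y_l}$ has active set $\cJ$. Since \eqref{eq:D} fails, there is an infinite sequence of multi-indices $k$, supported outside $\cJ$, with distinct lengths $a=|k|\ge2$ and with bounded $\omega=\sum k_l\lambda_l$. The polynomial $p_k=\sum_{m=0}^a\omega^mx^{a-m}/m!$ satisfies
\[
X\cdot(p_ky^k)=\big(x^2p_k'+(\omega-ax)p_k\big)y^k=\frac{\omega^{a+1}}{a!}\,y^k .
\]
So $\hat\tau=\sum_k\sqrt{a!}\,p_ky^k$ diverges, while $g=X\cdot\hat\tau$ converges.

The time-$\hat\tau$ flow $\hat\Phi$ of $X$ conjugates $X/(1+g)$ to $X$. It diverges, since its first component is $x/(1-x\hat\tau)$. It is a series in the variables $y_l$, $l\notin\cJ$, which vanish on the center manifold, and its coefficients are analytic in the other variables. Hence, for a normalization $\hat\Psi$ of $X/(1+g)$, the sums of $\hat\Phi\circ\hat\Psi$ are $\hat\Phi\circ\Psi^{\theta\pm}$. The Stokes operators therefore agree.
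\end{proof}

\begin{example}
Without \eqref{eq:D} the invariant itself may be incomplete. Let $Y$ be a non-resonant planar saddle that is not analytically linearizable (see \cite{IY}), and let $Y_0$ be its linear part. The fields $x^2\partial_x+Y$ and $x^2\partial_x+Y_0$ have the same model and trivial Stokes operators. An invariant surface $x=h(y)$ satisfies $Y\cdot h=h^2$, so $h=0$. An analytic conjugacy would thus preserve $\{x=0\}$ and linearize $Y$.
\end{example}

\section{Hamiltonian systems and the Hopf-zero singularity}\label{sec:appl}

Consider a Hamiltonian system with $n$ degrees of freedom,
\begin{equation}\label{eq:ham}
x^2\tfrac{dq}{dx}=\tfrac{\partial H}{\partial p}(q,p,x),\qquad
x^2\tfrac{dp}{dx}=-\tfrac{\partial H}{\partial q}(q,p,x).
\end{equation}
Suppose that $H(\cdot,\cdot,0)$ has a critical point at $0$ with non-zero eigenvalues $\pm\lambda_1,\ldots,\pm\lambda_n$, where $\lambda_i/\lambda_l\notin\R$ for $i\ne l$. For $n=1$ this is the limit system of \cite{K}.

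\begin{corollary}
Let \eqref{eq:ham} satisfy \eqref{eq:D}, as it does on an open dense set. A second system is equivalent to it by an analytic fibered transformation, symplectic on the fibers, if and only if the two systems have fibered symplectic normalizations with the same model and the same Stokes operators.
\end{corollary}

\begin{proof}
Fibered symplectic formal transformations form a group. Apply Theorem~\ref{thm:class}.
\end{proof}

In particular, the Stokes operators and the model determine the analytic class of the autonomous Hamiltonian field at $x=0$, whatever its small divisors.

\begin{corollary}
Let $d=2$. Every germ \eqref{eq:X} with a divergent formal center manifold is determined up to analytic conjugacy by its model and its Stokes operators.
\end{corollary}

\begin{proof}
Some $\Delta_j$ is non-zero, so at most one eigenvalue is inactive.
\end{proof}

For $\lambda_2=-\lambda_1$ this covers the Hopf-zero singularities
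\[
\dot x=x^2+by_1y_2+\ldots,\qquad \dot y_1=(\lambda+a_1x)y_1+\ldots,\qquad \dot y_2=(-\lambda+a_2x)y_2+\ldots,
\]
with no condition on $a_1,a_2,b$. It includes the volume-preserving ones and the real ones of heteroclinic type. For the latter, the jump of the center manifold is measured by the Stokes constant of \cite{BCS}. When the center manifold diverges, the corollary also removes the positivity and integrability assumptions from the completeness statement of \cite{Bi}.

\section{Proof of Theorem~\ref{thm:conv} and of Corollary~\ref{cor:smooth}}\label{sec:proof}

Make the substitution of Lemma~\ref{lem:pre}. Then $\hat\Phi$ becomes a series in $x$ whose coefficients are polynomial in $v$. Let $\Pi(x,v)$ be its truncation at order $x^8$, and put $\Phi=\Pi+x^4\tilde Q(x)z$ in the equation $Z\cdot\Phi=U^{-1}\tilde X(\Phi)$. The polynomial $\Pi$ solves this equation modulo $x^9$, and $\Pi(x,v)-\Pi(x,0)=O(x^4)$. So, for a suitable polynomial $\tilde Q$ invertible at $0$, the equation for $z$ is again linear and diagonal up to $O(t^{-2})$.

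We rename $v$ as $y$, and the new series for $z$ as $\hat\Phi$ and $\Phi_j$. The graphs $z=\Phi_j(t,y)$ are then formally invariant under the system
\begin{equation}\label{eq:prep}
\tfrac{dy}{dt}=\Lambda(t)y+f(t,y),\qquad \tfrac{dz}{dt}=\tilde\Lambda(t)z+g(t,y,z),\qquad f,g=O(t^{-2}).
\end{equation}
All diagonal entries have the form $\lambda+\mu/t$ with $\lambda\in\{0,\lambda_1,\ldots,\lambda_d\}$. Both $\hat y$ and $\hat\Phi$ are now $O(x^5)$, and conditions (a), (b) still hold. A series $\hat F(x,y)$ converges if $\hat F(x,x^Nv)$ does, as one sees on the coefficients. So it suffices to prove convergence in the new variables.

For a series $\phi=\sum\phi_kw^k$ with components $\phi^{(l)}$, and a polyradius $\rho$, put
\[
\|\phi\|_{n,\rho}=\max_l\sum_{|k|\le n}|\phi^{(l)}_k|\rho^k .
\]
A scalar $\rho$ stands for $(\rho,\ldots,\rho)$. If $h(0)=0$ and $\|h^{(l)}\|_{n,\rho}\le\rho'_l$ for all $l$, then $\|\phi\circ h\|_{n,\rho}\le\|\phi\|_{n,\rho'}$. Write $\phi_j=\Phi_j-\phi_{j,0}$, regarded as a series in $w=y-y_j$, and define
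\[
\ell_{j,n}(t)=\min\{\ell\ge0:\ \|\phi_j(t)\|_{n,e^{-\ell}}\le1\},\qquad n\ge1.
\]
This number is finite and non-decreasing in $n$. Our aim is to bound it independently of $n$. \emph{The constants $C,c>0$ may change from line to line, but they never depend on $n$.}

\subsection{Step 1: The center manifold on half-planes}

Fix $j$, and write $\theta=\theta_j$ and $s=e^{-i\theta}t$. For large constants $\gamma$ and $R$, put
\[
\sigma=\sigma_j=s-\gamma\log s,\qquad U_j=\{\re\sigma_j\ge R\}.
\]
The domain $U_j$ contains the far part of every closed subsector of $|\arg t-\theta|<\frac\pi2$. In the variable $\sigma$ the system \eqref{eq:prep} has remainders bounded by $C|\sigma|^{-2}$, and diagonal entries
\[
a(\sigma)=a_\infty+(\gamma a_\infty+\mu)/s+O(s^{-2}),\qquad a_\infty=\lambda e^{i\theta},\qquad a'(\sigma)=O(\sigma^{-2}).
\]
We take $\gamma$ so large that the argument of $\gamma a_\infty+\mu$ is within $\frac\pi8$ of $\pi$ whenever $a_\infty<0$. The next lemma is of a classical type; compare \cite{Co}.

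\begin{lemma}\label{lem:half}
For large $R$, the coefficients of $\Phi_{j-1},\Phi_j$ and the branches $y_{j-1},y_j$ extend to $U_j$. The branches and the constant terms are bounded by $1$ there. If $\Delta_j\not\equiv0$ and $\lambda_ie^{i\theta}<0$, then on $U_j$
\begin{equation}\label{eq:jump}
\Delta_j=s_i\,e^{\lambda_it}t^{\mu_i}\big(\mathbf e_i+O(1/\sigma)\big),\qquad s_i\ne0,
\end{equation}
where $\mathbf e_i$ is the $i$-th basis vector and the error term is at most $\frac12$.
\end{lemma}

\begin{proof}
Let $S_\beta=\{|\arg(\sigma-R)|\le\beta\}$. For each of the numbers $\lambda_le^{i\theta}$ and $(\lambda_l-\lambda_m)e^{i\theta}$ that is not in $(-\infty,0]$, call it $a_\infty$, choose $|\alpha|<\frac\pi2$ with $\re(a_\infty e^{i\alpha})>0$. Fix $\beta_0\in(\frac\pi4,\frac\pi2)$ larger than all these $|\alpha|$. A bounded solution of $v'=av+h$ on $S_\beta$, $\beta\ge\beta_0$, with such a limit $a_\infty$, is given by
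\begin{equation}\label{eq:int}
v(\sigma)=-\int_\sigma^{\sigma+\infty e^{i\alpha}}e^{-\int_\sigma^{\sigma'}a}\,h(\sigma')\,d\sigma'.
\end{equation}

Let $(y,z)$ be one of the two branches together with its constant term. It is $O(\sigma^{-2})$ on closed subsectors. Suppose that it is bounded by $1$ on $S_\beta$, which for large $R$ is true when $\beta=\beta_0$. Each component solves $v'=av+h$ with $|h|\le C|\sigma|^{-2}$. We claim that $|v|\le C/R$, with $C$ independent of $\beta$.
\begin{itemize}
\item If $a_\infty\notin(-\infty,0]$, use \eqref{eq:int}.
\item If $a_\infty<0$, integrate vertically outward from the rays $\arg\sigma=\pm\frac\pi4$. By the choice of $\gamma$, the homogeneous solution decreases in modulus along these paths.
\item If $a_\infty=0$, integrate from the real axis along circles centered at $R$. On these arcs $\int|a|\le C$ and $\int|h|\le C/R$.
\end{itemize}
For large $R$ the bound therefore improves to $\frac12$. Since the solution is small far out in every closed subsector, it then extends to a slightly larger $S_\beta$ with bound $1$. By continuity it extends to $U_j$. The other coefficients solve linear systems along it, so they extend as well.

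The jump solves a linear system $\Delta'=(\diag(a_l)+O(\sigma^{-2}))\Delta$ on $U_j$. Because the eigenvalues have distinct arguments, the limits of $a_l$ and $a_l-a_i$ are not in $(-\infty,0]$ for $l\ne i$. Look for a solution $W=e^{\lambda_it}t^{\mu_i}w$. Express $w_l$, $l\ne i$, by \eqref{eq:int}, and $w_i$ as $1$ plus a horizontal integral from infinity. This is a contraction, and it gives $w=\mathbf e_i+O(1/\sigma)$.

Choose $s_i$ so that the $i$-th component of $\Delta_j-s_iW$ vanishes at $\sigma=R$. On $S_{\beta_0}$, integrate this component along the rays from $R$, where the kernel decays exponentially, and use \eqref{eq:int} for the others. This gives $\sup|\Delta_j-s_iW|\le CR^{-2}\sup|\Delta_j-s_iW|$. Hence $\Delta_j=s_iW$.
\end{proof}

\subsection{Step 2: Convexity of the radius}

\begin{itshape}
Let $L_n$ be the maximum over $j$ of the values of $\ell_{j-1,n}$ and $\ell_{j,n}$ at the base point $\sigma_j=R$. We show that
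\begin{equation}\label{eq:prop}
\ell_{j-1,n},\ \ell_{j,n}\ \le\ L_n+C\log|\sigma_j|\qquad\text{on }U_j .
\end{equation}
\end{itshape}

\begin{lemma}\label{lem:convex}
Let $\ell$ be one of the functions $\ell_{j,n}$. Let $\xi$ be the coordinate $\sigma$ on one of its two half-planes, or the coordinate $t$ far out in a closed subsector of $\Sigma_j$. For $|e|\le1$, as long as the segments involved stay in that domain,
\[
\ell(\xi)\le\ell(\xi+e)+C,\qquad 2\ell(\xi)\le\ell(\xi+e)+\ell(\xi-e)+C|\xi|^{-2}.
\]
\end{lemma}

\begin{proof}
Center \eqref{eq:prep} at the solution $(y_j,\phi_{j,0})$. The invariance of the graph gives
\[
\phi_j(\xi,w)=K^\pm\big(w,\phi_j(\xi\pm e,h^\pm(w))\big),
\]
where $h^\pm$ and $K^\pm$ come from the flow between $\xi$ and $\xi\pm e$. On a large fixed polydisc,
\[
h^\pm(w)=e^{\alpha^\pm}w+O(|\xi|^{-2}|w|),\qquad K^\pm(w,z)=e^{-\beta^\pm}z+O\big(|\xi|^{-2}|(w,z)|\big).
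\]
Here $\alpha^\pm,\beta^\pm$ are the integrals of the diagonal matrices from $\xi$ to $\xi\pm e$. They are bounded, and both $\alpha^++\alpha^-$ and $\beta^++\beta^-$ are $O(|\xi|^{-2})$.

Put $\rho^\pm_l=(1-C|\xi|^{-2})\exp(-\ell(\xi\pm e)-\re\alpha_l^\pm)$. Cauchy's estimates and the composition rule give
\[
\|\phi_j^{(l)}(\xi)\|_{n,\rho^\pm}\le e^{-\re\beta_l^\pm}+C|\xi|^{-2}.
\]
As $\phi_j$ has no constant term, dividing the radius by $M\ge1$ divides the norm by at least $M$. This proves the first inequality.

By the Cauchy--Schwarz inequality, applied to each component, the norm for the polyradius $(\sqrt{\rho_l^+\rho_l^-})_l$ is at most $1+C|\xi|^{-2}$. Each entry of this polyradius is at least $(1-C|\xi|^{-2})\exp\big(-\frac12\ell(\xi+e)-\frac12\ell(\xi-e)\big)$. Dividing it by $1+C|\xi|^{-2}$ proves the second inequality.
\end{proof}

Fix $|\beta|<\frac\pi2$, and let $u_m=\ell(R+me^{i\beta})$ in the coordinate $\sigma_j$. By (a), this sequence is bounded for each fixed $n$. By the lemma, its increments $d_m=u_{m+1}-u_m$ satisfy $d_{m'}\ge d_m-C/(m+1)$ for all $m'>m$. Boundedness then forces $d_m\le C/(m+1)$. Summing gives \eqref{eq:prop} on the ray, with $C$ independent of $\beta$ and $n$. By continuity it holds on all of $U_j$.

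\subsection{Step 3: Interpolation between two branches}

\begin{itshape}
Suppose that $\Delta_j\not\equiv0$, and let $i$ be as in \eqref{eq:jump}. We show that deep inside $U_j$ the radius in the direction of $\Delta_j$ improves from $r$ to $\sqrt r$.
\end{itshape}

\medskip
Let $D$ be the $i$-th component of $\Delta_j$, and let $V=\Delta_j/D$. By \eqref{eq:jump}, $V$ is bounded on $U_j$ and
\begin{equation}\label{eq:lower}
|D|\ge e^{-|\lambda_i|\re\sigma}\,|\sigma|^{-C}.
\end{equation}

\begin{lemma}\label{lem:hermite}
Let $0<r\le e^{-L_n}$. There is a polynomial $H(t,y)$ in $y$, holomorphic in $t\in U_j$, which has the same $n$-jet as $\Phi_{j-1}$ at $y_{j-1}(t)$ and as $\Phi_j$ at $y_j(t)$. For constants $C,C_0$ independent of $n$ and $r$,
\[
|H(t,y_{j-1}+\zeta V+\eta)|\le C\qquad\text{if}\quad |\zeta|,|D(t)|\le\sqrt r\,|t|^{-C_0},\quad|\eta|\le r|t|^{-C_0}.
\]
\end{lemma}

\begin{proof}
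Since $V$ is bounded and $V_i=1$, we may assume $\eta_i=0$. Then $(\zeta,\eta)$ are affine coordinates, in which the two branches are $(\zeta_-,0)=(0,0)$ and $(\zeta_+,0)=(D,0)$. Let $\Phi_\kappa^-(\zeta)$ and $\Phi_\kappa^+(\zeta)$ be the coefficients of $\eta^\kappa$ in $\Phi_{j-1}^{\le n}$ and $\Phi_j^{\le n}$. With $p=\zeta(\zeta-D)$, Hermite interpolation gives a polynomial with the required jets,
\[
H=\sum_{|\kappa|+m\le n}(A_{\kappa m}+B_{\kappa m}\zeta)\,p^m\eta^\kappa .
\]
Its coefficients are
\[
A_{\kappa m}=\sum_\pm\Res_{\zeta=\zeta_\pm}\frac{(\zeta-D)\Phi_\kappa^\pm}{p^{m+1}},\qquad
B_{\kappa m}=\sum_\pm\Res_{\zeta=\zeta_\pm}\frac{\Phi_\kappa^\pm}{p^{m+1}}.
\]

Let $F$ be one of these coefficients. By \eqref{eq:prop}, each of the two Taylor polynomials is bounded by $2$ on a polydisc of radius $r|\sigma|^{-C}$ about its branch. Compute the residues on circles of radius $\varrho=\min(r|\sigma|^{-C},|D|/2)$. On these circles $|p|\ge\varrho|D|/2$, so
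\[
|F|\le C\varrho^{-|\kappa|-m}(2/|D|)^{m+1}.
\]
By \eqref{eq:lower}, $F$ is of exponential type on $U_j$, and on the boundary $\re\sigma=R$ it satisfies
\begin{equation}\label{eq:AB}
|F|\le r^{-|\kappa|-m}\,|\sigma|^{C(|\kappa|+m+1)}.
\end{equation}

Next, $F$ is bounded on the arc of condition (b). Indeed, by (b) and \eqref{eq:lower}, replacing both Taylor polynomials by $\Phi_{j-1}^{\le N}$, with $N$ large, changes $F$ by a bounded amount. After this replacement, $F$ is an integral over a large fixed circle in $\zeta$, whose integrand is bounded by (a).

The arc divides the far part of $U_j$ into two regions, each contained in an angle smaller than $\pi$. By the Phragm\'en--Lindel\"of theorem, $F\sigma^{-C(|\kappa|+m+1)}$ is bounded in both. A bounded holomorphic function on a half-plane is bounded by its supremum on the boundary. Hence \eqref{eq:AB} holds on all of $U_j$.

On the domain in the statement, $|p|\le2r|t|^{-2C_0}$. So the powers of $r$ cancel in each term of $H$, and for large $C_0$ the terms are dominated by a geometric series. The one exception is $A_{00}=\phi_{j-1,0}$, which is bounded by $1$.
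\end{proof}

\subsection{Step 4: Propagation of the gain around a circle}

\begin{itshape}
Suppose that $L=L_n$ is large, and put
\[
r=e^{-L},\qquad T=L^{3/2},\qquad m_*=\lceil m(1-L^{-1/4})\rceil\quad\text{for }m\ge1 .
\]
We show that at $|t|\approx2T$, on every branch, the jet of order $n_{**}=(n_*)_*$ has an improved radius in all the active directions.
\end{itshape}

\medskip
The constants, and the meaning of ``large'', are independent of $n$ and $L$. We write $E$ for $T^C$ and $\varepsilon$ for $e^{-cT}$, adjusting $C$ and $c$ finitely many times. Thus $E=r^{-o(1)}$, while $\varepsilon$ is smaller than any fixed power of $r$.

Let $\theta_j^*=\frac12(\theta_j+\theta_{j+1})$, let $\vartheta$ be the smallest gap between the $\theta_j$, and put
\[
W_j=\{T<|t|<4T,\ |\arg t-\theta_j^*|<\tfrac\pi2+\tfrac\vartheta4\}\subset U_j\cup U_{j+1}.
\]
Let $D_j$ and $D_j^\pm$ be the discs of radius $c_0T$ centered at $2Te^{i\theta_j}$ and $\pm2iTe^{i\theta_j^*}$. We fix $c_0$ so small that the doubles of $D_j,D_{j+1},D_j^\pm$ are relatively compact in $W_j$.

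\paragraph{Common coordinates.}
There is a formal matrix $\hat G=I+O(x)$ that reduces the linearization of the $y$-equation along $\hat y$ to $\Lambda(t)$. By Theorem~\ref{thm:sum} it is 1-summable in all but finitely many directions. Let $y_T,G_T$ be the truncations of $\hat y,\hat G$ at order $\lfloor cT\rfloor$, with $c$ small. For $T\le|t|\le4T$ they are $\varepsilon$-close to the sums on closed subsectors. Define $u$ by
\[
y=y_T+G_Tu .
\]
On $W_j$ the branch $y_j$ becomes $u=u_j(t)$, with $|u_j|\le\varepsilon$. The variable $v=u-u_j=G_T^{-1}w$ satisfies
\begin{equation}\label{eq:v}
\tfrac{dv}{dt}=\Lambda(t)v+O(\varepsilon|v|+|v|^2).
\end{equation}

\begin{lemma}\label{lem:center}
Let $F$ be holomorphic and bounded by $C$ on $|u|\le r^2$, with zero $m$-jet ($m\ge1$) at a point of $|u|\le\varepsilon$. For large $L$, its Taylor coefficients of order at most $m_*$, at any point of $|u|\le\varepsilon$, are bounded by $1$.
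\end{lemma}

\begin{proof}
By Schwarz's lemma, $|F|\le C(6\varepsilon/r^2)^{m+1}$ on $|u|\le2\varepsilon$. If $|k|\le m_*$, then $m+1-|k|\ge mL^{-1/4}$. So the $k$-th coefficient is at most
\[
C(6/r^2)^{m+1}\varepsilon^{m+1-|k|}\le C\exp(6mL-cmL^{5/4}).\qedhere
\]
\end{proof}

Write $\Phi_j^{\le n}=\sum b_{j,k}(t)u^k$. By \eqref{eq:prop}, this polynomial is bounded by $2$ on $|u|\le r/E$. Hence
\begin{equation}\label{eq:base}
|b_{j,k}|\le2(E/r)^{|k|}\qquad\text{on }W_j .
\end{equation}

\paragraph{The gain on one disc.}
Suppose that $\Delta_j\not\equiv0$, with $i$ as in \eqref{eq:jump}. On the double of $D_j$ the vector $e^{-\lambda_it}t^{-\mu_i}G_T^{-1}\Delta_j$ is bounded. By \eqref{eq:v}, its $l$-th component solves
\[
z'=\big(\lambda_l-\lambda_i+O(1/T)\big)z+O(\varepsilon).
\]
For $l\ne i$, integrate along a segment of length $c_0T$ on which the homogeneous solution grows exponentially. This gives $|z|\le\varepsilon$ on $D_j$. So the direction of $G_T^{-1}V$ is $\varepsilon$-close to that of $\mathbf e_i$.

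By Lemma~\ref{lem:hermite}, for $t\in D_j$ the polynomial $H$ is therefore bounded by $C$ on the polydisc
\[
|u_i|\le\sqrt r/E,\qquad |u_l|\le r/E\quad(l\ne i).
\]
Apply Cauchy's estimates to $H$, and Lemma~\ref{lem:center} to $H-\Phi_j^{\le n}$ and $H-\Phi_{j-1}^{\le n}$. For $|k|\le n_*$ we obtain
\begin{equation}\label{eq:gain}
|b_{j,k}-b_{j-1,k}|\le2,\qquad |b_{j,k}|\le C(E/r)^{|k|}\,r^{k_i/2}\qquad\text{on }D_j .
\end{equation}
By Lemma~\ref{lem:equal}, the first inequality also holds when $\Delta_j\equiv0$.

\paragraph{Going around the circle.}
Fix $i\in\cJ$ and $|k|\le n_*$. Suppose that, for some $j$ and some $\omega\in(0,\frac12]$,
\[
|b_{j,k}|\le C(E/r)^{|k|}r^{\omega k_i}\qquad\text{on }D_j.
\]
By \eqref{eq:base} and the two-constants theorem in $W_j$, the same bound holds on $D_{j+1}\cup D_j^+\cup D_j^-$, with $\omega$ multiplied by a positive constant. This constant is independent of $T$, by scaling. The right side is at least $1$, so the first inequality of \eqref{eq:gain} passes the bound on to $b_{j+1,k}$ on $D_{j+1}$.

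Start from the second inequality of \eqref{eq:gain} and go once around the circle. For each $k$, use the $i\in\cJ$ with the largest $k_i$. We find a fixed $\omega\in(0,\frac12]$ such that, for all $j$ and all $|k|\le n_*$,
\[
|b_{j,k}|\le C(E/r)^{|k|}\,r^{\omega\sum_{i\in\cJ}k_i}\qquad\text{on }D_j^\pm .
\]
If $\cJ$ is empty, this is just \eqref{eq:base}.

So the part of $\Phi_j^{\le n}$ of degree at most $n_*$ in $u$ is bounded by $C$ on the polydisc of polyradius
\[
\rho_l=r^{1-\omega}/E\quad(l\in\cJ),\qquad \rho_l=r/E\quad(l\notin\cJ).
\]
The remaining part is bounded by $C$ on $|u|\le r^2$, and Lemma~\ref{lem:center} applies to it with $m=n_*$. Expand both parts at $u_j$ and enlarge $E$. In the variable $v$ we get
\begin{equation}\label{eq:aniso}
\|\phi_j(t)\|_{n_{**},\rho}\le1,\qquad t\in D_j^\pm .
\end{equation}

\subsection{Step 5: The inactive directions and the return to the base points}

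\begin{itshape}
We show that there are $c_2>0$ and $L_*$ such that
\begin{equation}\label{eq:main}
L_{n_{**}}\le(1-c_2)L_n\qquad\text{whenever }L_n\ge L_* .
\end{equation}
\end{itshape}

By \eqref{eq:D} there are $|e|=1$ and $c_1>0$ with $\re(\lambda_le)\ge4c_1$ for all $l\notin\cJ$. This is the only use of \eqref{eq:D}. Let $t_1$ be one of the two points $e^{i\theta_j^*}(\sqrt T\pm i\lfloor2T\rfloor)$. Put $S=\delta L$ and $t_0=t_1-Se$, with $\delta>0$ to be chosen. Both points lie in $D_j^\pm$. By invariance,
\[
\phi_j(t_1,v)=K\big(h(v),\phi_j(t_0,h(v))\big).
\]
Here $h$ is the flow of \eqref{eq:v} from $t_1$ to $t_0$, and $K$ is the $z$-component of the centered flow from $t_0$ to $t_1$.

By Gronwall's lemma there is a constant $C_1\ge4c_1$ with the following properties. The map $K$ vanishes at $0$ and is bounded by $1$ on the polydisc of radius $e^{-C_1S}$. On the polydisc of the same radius,
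\[
h^{(l)}(v)=\gamma_lv_l+O\big(e^{C_1S}(\varepsilon|v|+|v|^2)\big),
\]
where $|\gamma_l|\le e^{C_1S}$ for all $l$, and $|\gamma_l|\le e^{-3c_1S}$ for $l\notin\cJ$.

Take $\delta=\omega/(10C_1)$ and $r_1=re^{c_1S}$. For large $L$ we get
\[
\|h^{(l)}\|_{n_{**},r_1}\le2re^{-2c_1S}\quad(l\notin\cJ),\qquad
\|h^{(l)}\|_{n_{**},r_1}\le r^{1-\omega}e^{-2c_1S}\quad(l\in\cJ).
\]
In both cases the bound is at most $e^{-c_1S}\rho_l$.

Fix $N\ge2C_1/c_1$. By (a), the coefficients of $\phi_j$ of degree less than $N$ are bounded independently of $n$ and $T$. For the others we use \eqref{eq:aniso}. This gives
\[
\|\phi_j(t_0,h)\|_{n_{**},r_1}\le Cr^{1-\omega}+e^{-Nc_1S}.
\]
So both arguments of $K$ have norm $o(e^{-C_1S})$, and hence $\|\phi_j(t_1)\|_{n_{**},r_1}\le1$. Since $G_T=I+O(1/T)$, it follows that
\[
\ell_{j,n_{**}}(t_1)\le(1-c_1\delta)L+1 .
\]

The chord $t(m)=e^{i\theta_j^*}(\sqrt T+im)$, $|m|\le\lfloor2T\rfloor$, joins the two choices of $t_1$ inside a closed subsector of $\Sigma_j$. By Lemma~\ref{lem:convex}, the second differences of $\ell_{j,n_{**}}(t(m))$ are at least $-C/(T+m^2)$. So the value at $m=0$ exceeds the larger of the two end values by at most
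\[
CT\sum_m\frac1{T+m^2}\le C\sqrt T .
\]
The point $t(0)$ is at distance $O(\sqrt T)$ from the base points of $U_j$ and $U_{j+1}$. The first inequality of Lemma~\ref{lem:convex} then gives
\[
L_{n_{**}}\le(1-c_1\delta)L+CL^{3/4},
\]
which proves \eqref{eq:main}.

\subsection{Step 6: Convergence}

Enlarge $L_*$ so that $2L_*^{-1/4}\sum_{\nu\ge0}(1-c_2)^{\nu/4}\le\frac12$. Given $n\ge2$, apply \eqref{eq:main} repeatedly, starting from $n_0=n$, until an index with $L_{n_\nu}<L_*$ is reached. This takes finitely many steps. At each step $n_{\nu+1}\ge n_\nu(1-2L_{n_\nu}^{-1/4})$. The numbers $L_{n_\nu}$ decrease geometrically, so the relative losses of degree add up to at most $\frac12$. The final index is thus at least $n/2$, and $L_{\lfloor n/2\rfloor}<L_*$. Since $n$ was arbitrary,
\[
L_n\le L_*\qquad\text{for all }n .
\]

By \eqref{eq:prop}, each $\Phi_j$ now converges, and is bounded by $2$, on $|y-y_j(t)|\le|t|^{-C}$. Consecutive sums agree near the center manifold, far out in the closed subsectors of $|\arg t-\theta_j|<\frac\pi2$. If $\Delta_j\equiv0$, this is Lemma~\ref{lem:equal}. Otherwise, apply Lemma~\ref{lem:hermite} with $r=e^{-L_*}$. The polynomials $H$ are then bounded, uniformly in $n$, on a polydisc of radius $|t|^{-C}$, which is much larger than $|\Delta_j|$. By Schwarz's lemma they converge near the two branches both to $\Phi_{j-1}$ and to $\Phi_j$.

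Take $N>C$ and substitute $y=\hat y^{\le N}(x)+x^Nv$. The $\Phi_j$ glue to a bounded holomorphic function of $(x,v)$, for $x$ in a punctured disc and $|v|<1$. It extends holomorphically to $x=0$. The terms of $\Phi_j$ of degree greater than $m$ contribute $O(|x|^{(N-C)m})$ to it. So, by (a), its Taylor series is $\hat\Phi(x,\hat y^{\le N}(x)+x^Nv)$. This series therefore converges, and so does $\hat\Phi$. Theorem~\ref{thm:conv} is proved. \qed

\subsection{Proof of Corollary~\ref{cor:smooth}}

The smooth conjugacy satisfies $X\cdot\Phi=\tilde X\circ\Phi$ and $\bar X\cdot\Phi=0$. Pass to the variables of \eqref{eq:prep}, and expand $\Phi$ along $y_j$ in powers of $(w,\bar w)$. By hypothesis, the coefficients of the monomials containing $\bar w$ are $O(|t|^{-N})$ for all $N$ on closed subsectors. We claim that they vanish.

If not, let $\zeta(t;w,\bar w)$ be the sum of such terms of the lowest total degree. The two equations give
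\[
\partial_t\zeta+D_w\zeta\cdot B(t)w=\tilde B(t)\zeta,\qquad
\partial_{\bar t}\zeta+D_{\bar w}\zeta\cdot\overline{B(t)w}=0,
\]
where $B=\Lambda+D_yf$ and $\tilde B=\tilde\Lambda+D_zg$ are holomorphic along the branch. Let $Y,\tilde Y$ be fundamental matrices of these two linear systems. Then
\[
\zeta=\tilde Y\zeta_0\big(Y^{-1}w,\overline{Y^{-1}w}\big),
\]
where $\zeta_0$ is a polynomial with constant coefficients.

Take a half-plane $\re(e^{-i\theta}t)\ge R'$, with $\theta\in(\theta_j,\theta_{j+1})$ generic and $R'$ large. On it, the contraction in the proof of Lemma~\ref{lem:half} provides $Y$ and $\tilde Y$ of the form $(I+O(1/t))\diag(e^{\lambda t}t^\mu)$. Up to these bounded changes of frame, a non-zero coefficient of $\zeta_0$ gives a coefficient of $\zeta$ of size $e^{\re\omega t}|t|^\nu$. Such a function cannot be $O(|t|^{-N})$ for all $N$ at both ends of the boundary line. So $\zeta_0=0$, which proves the claim.

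The expansions of $\Phi$ along the branches are thus series in $w$ alone, and their coefficients are holomorphic because $\bar X\cdot\Phi=0$. They satisfy (a), and Taylor's formula gives (b). Hence the Taylor series of $\Phi$ at $0$ is unramified, and Theorem~\ref{thm:conv} applies. \qed

\end{document}
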